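\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\Gm{{\mathbb G}_m}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ago}{\mathfrak{a}}
\newcommand{\ggo}{\mathfrak{g}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\deu}{\,d\mathrm{Eu}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
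\newtheorem{remark}[thm]{Remark}
\newtheorem*{problem*}{Problem}

\numberwithin{equation}{section}

\begin{document}

\title{The Igusa zeta function of a reductive prehomogeneous vector space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula, in terms of roots and weights, for the Igusa zeta function of any prehomogeneous vector space of a split reductive group. It shows that, away from an explicit finite set of residue characteristics, this zeta function is a single rational function of $q^{-1}$ and $q^{-s}$. For the invariant of degree $40$ of $\GL_4\times\GL_5$ the formula holds when $p\geq 7$, and it is a finite sum over faces of alcoves of type $\mathrm{E}_8$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $F$ be a non-archimedean local field with valuation $v$, ring of integers $\calO$ and residue field $\FF_q$ of characteristic $p$. Let $G$ be a split connected reductive group over $\Z$, and let $V$ be a representation of $G$ on a free $\Z$-module of finite rank. The pair $(G,V)$ is \emph{prehomogeneous} if $G(\C)$ has an open orbit on $V(\C)$. The irreducible hypersurfaces in the complement of this orbit are then cut out by primitive polynomials in $\Z[V]$, called the \emph{basic relative invariants}. If $f_1,\dots,f_n$ are distinct basic relative invariants, their Igusa zeta function is
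\[
Z_F(s_1,\dots,s_n)=\int_{V(\calO)}|f_1(x)|^{s_1}\cdots|f_n(x)|^{s_n}\,dx,\qquad \mathrm{Re}(s_i)>0,
\]
where $V(\calO)$ has volume one. It encodes the number of solutions of the congruences $v(f_i(x))\geq r_i$ for all $r_1,\dots,r_n$.

Sato and Kimura \cite{SK} sorted the irreducible regular prehomogeneous vector spaces into $29$ types, and Igusa set out to compute their zeta functions. He and others did so for most of the types, one at a time; see \cite{IgusaSing, IgusaBook} and the surveys \cite{Denef, Meuser}. The answers are \emph{universal} in the sense of \cite{IgusaUniv}: they are obtained by evaluating one rational function at $(q^{-1},q^{-s})$. A general polynomial does not have this property. Igusa's programme thus leads to the following problem.

\begin{problem*}
Determine $Z_F$ for every prehomogeneous vector space of a split reductive group, and decide whether it is always universal.
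\end{problem*}

Several general results were known. Denef's formula \cite{Denef} expresses $Z_F$ through the numbers of $\FF_q$-points on the strata of an embedded resolution, but it does not say how these numbers vary with $q$. Denef and Meuser \cite{DM} proved the functional equation which Igusa had conjectured for universal zeta functions. Kimura, Sato and Zhu \cite{KSZ} related the poles to the $b$-function for the reduced irreducible regular spaces. For a single invariant, the constant term of $Z_F$ is governed by the number of $\FF_q$-points of a nullcone, which is a polynomial in $q$ by work of Clarke and Premet \cite{CP}. To our knowledge, neither a formula nor universality had been proved in general, or for the space $\Z^4\otimes\wedge^2\Z^5$ which parametrizes quintic fields and rings \cite{WY, Bhargava}.

Let $T\subset G$ be a split maximal torus, $\Phi$ the set of roots, and $\Psi$ the multiset of weights of $V$. We call a prime $p$ \emph{admissible} if $X^*(T)/\Z S$ has no $p$-torsion for every $S\subset\Psi$. Only finitely many primes are not admissible. Our main result solves the problem at all admissible primes.

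\begin{thm}\label{main}
Let $(G,V)$ be prehomogeneous, and let $f_1,\dots,f_n$ be distinct basic relative invariants. Let $\calZ\in\Q(u,t_1,\dots,t_n)$ be the rational function defined by \eqref{eq:M} and \eqref{eq:Z} in terms of the roots, the weights and the characters of the basic relative invariants. Then
\[
Z_F(s_1,\dots,s_n)=\calZ(q^{-1},q^{-s_1},\dots,q^{-s_n})
\]
for every non-archimedean local field $F$ of admissible residue characteristic.
\end{thm}

We do not assume that $V$ is irreducible or regular, or that it has finitely many orbits. For representation spaces of quivers every prime is admissible. For $\Z^4\otimes\wedge^2\Z^5$ every $p\geq7$ is admissible, and Theorem \ref{thm:quintic} gives a version of the formula which involves no choices. It is a large finite sum, and we have not reduced it to lowest terms. The theorem is false without the hypothesis on $p$, and it is false for non-reductive groups; see section \ref{ssec:examples}.

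\subsection{The method of proof}

We write the characteristic function of a congruence condition as an alternating sum of characteristic functions of lattices, and then integrate term by term. This works for every representation, prehomogeneous or not.

To state the result, put $\calA=X_*(T)\otimes\R$ and let $\calA^+$ be the closed dominant chamber. Put $\ago=\Hom(X^*(G),\R)$, fix a norm on it, and let $\pi:\calA\to\ago$ be the projection. For $\chi\in X^*(G)$, let $\Z[V]_\chi$ be the module of polynomials satisfying $f(gx)=\chi(g)f(x)$. For $b\in\ago$ set
\[
D(b)=\{x\in V(\calO): v(f(x))\geq\chi(b)\ \text{ for all }\chi\in X^*(G)\text{ and }f\in\Z[V]_\chi\}.
\]
Let $W$ be the Weyl group, $W_y$ the stabilizer of $y\in\calA^+$, and $W(u)$, $W_y(u)$ their Poincar\'e polynomials. With $a^+=\max(a,0)$, define
\begin{equation}\label{eq:h}
e(y)=\sum_{\psi\in\Psi}\ceil{\psi(y)}^+-\sum_{\al\in\Phi}\ceil{\al(y)}^+,
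\qquad
h(y)=\frac{W(u)}{W_y(u)}\,u^{e(y)}\in\Z[u,u^{-1}].
\end{equation}
For an integer $R\geq0$ consider the compact polytope
\[
\Omega(b,R)=\{y\in\calA^+:\pi(y)=b,\ \al(y)\leq R\text{ for all }\al\in\Phi\}.
\]
The hyperplanes $\beta=j$, for nonzero $\beta\in\Phi\cup\Psi$ and $j\in\Z$, cut it into finitely many relatively open cells. The function $h$ is constant on each cell.

\begin{thm}\label{volume}
There is a constant $c$, depending only on $G$ and $\Psi$, with the following property. If $p$ is admissible, $b\in\ago$ and $R\geq c\|b\|$ is an integer, then
\[
\vol D(b)=\sum_{\sigma}(-1)^{\dim\sigma}h(\sigma)\Big|_{u=q^{-1}},
\]
where $\sigma$ runs over the cells of $\Omega(b,R)$.
\end{thm}

Each point $y$ of the Bruhat--Tits building of $G$ defines a lattice $L_y\subset V(F)$. For fixed $x$, the set $C_x$ of those $y$ with $x\in L_y$ is convex. We show that $x\in D(b)$ exactly when $C_x$ has a point above $b$. A truncation of this slice of $C_x$ therefore has Euler characteristic $1$ if $x\in D(b)$, and $0$ otherwise. Integrating in $x$ and grouping the cells into $G(\calO)$-orbits gives Theorem \ref{volume}. Theorem \ref{main} follows by summing geometric series.

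Both halves of the argument have antecedents. Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV} use an alternating sum of this kind over a subdivided building to describe the depth $r$ part of a Lie algebra. Detecting an optimal point of the building by the semistability of a reduction goes back to Moy and Prasad \cite{MP}; see also Burnol \cite{Burnol}, and Reeder and Yu \cite{RY} for the use of a ramified extension. The final summation is the usual one for Newton polyhedra \cite{DH}. What we add is the extension of these ideas to arbitrary representations and characters, and the resulting formula for $Z_F$.

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes notation for invariants and for the building. Section \ref{sec:orbits} describes the $G(\calO)$-orbits on the building and the truncation. In section \ref{sec:computation} we prove Theorems \ref{volume} and \ref{main}, taking Proposition \ref{prop:key} for granted. Section \ref{sec:quintic} treats the invariant of degree $40$. Proposition \ref{prop:key} is proved in section \ref{sec:key}.

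\section{Preliminaries on invariants and buildings}\label{sec:prelim}

This section collects the standard facts that we need. We fix a uniformizer $\varpi$ of $F$, with $v(\varpi)=1$, and put $K=G(\calO)$. The pair $(G,V)$ is arbitrary unless we say otherwise.

\subsection{Relative invariants}\label{ssec:inv}

Suppose that $(G,V)$ is prehomogeneous. Let $f_1,\dots,f_l$ be all of its basic relative invariants, and let $\chi_1,\dots,\chi_l$ be their characters. By \cite[\S4]{SK}, the $\chi_i$ are linearly independent, and every polynomial relative invariant over $\C$ is a constant multiple of a monomial in the $f_i$. Since $G$ is split, each line $\C f_i=\C[V]_{\chi_i}$ is defined over $\Q$. This is why $f_i$ may be taken primitive in $\Z[V]$.

By Gauss's lemma, every element of $\Z[V]_\chi$ is an integer multiple of a monomial in the $f_i$. Hence
\begin{equation}\label{eq:Dpv}
D(b)=\{x\in V(\calO): v(f_i(x))\geq\chi_i(b)\text{ for }1\leq i\leq l\}.
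\end{equation}

\subsection{Admissible primes}

\begin{lemma}\label{lem:adm}
\leavevmode
\begin{enumerate}
\item If $G$ is a product of general linear groups and $V$ is a representation space of a quiver, then every prime is admissible.
\item Suppose that $X^*(T)$ is the root lattice of a root system containing $\Psi$. Then every good prime for that root system is admissible. For type $\mathrm{E}_8$ these are the primes $p\geq7$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) every weight is a difference of two standard basis vectors of $X^*(T)$. A set $S$ of weights thus defines a graph, and $X^*(T)/\Z S$ is free on its connected components.

In (2) the roots lying in $\Z S$ form a closed subsystem which spans $\Z S$. The quotient of the root lattice by the span of a closed subsystem has torsion only at bad primes \cite[I, \S4]{SS}.
\end{proof}

\subsection{The building}

Let $\calB$ be the extended Bruhat--Tits building of $G$ over $F$, with standard apartment $\calA$. We normalize it so that $K$ fixes $0\in\calA$ and $\la(\varpi)$ translates $\calA$ by $\la$, for $\la\in X_*(T)$. Let $N$ be the normalizer of $T$, and let $\mathbf{x}_\al:\mathbb{G}_a\to G$ be the root subgroups. We use the following facts; see \cite[\S\S6--7]{BT} and \cite{Tits}.

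\begin{enumerate}
\item[(B1)] Any two points lie in an apartment $g\calA$ with $g\in G(F)$. The segment joining them does not depend on the apartment, and it varies continuously with its endpoints. In particular, nonempty convex subsets of $\calB$ are contractible.
\item[(B2)] The pointwise stabilizer of a nonempty finite set $Y\subset\calA$ is generated by its pointwise stabilizer in $N(F)$ and by the elements $\mathbf{x}_\al(a)$ with $v(a)\geq\al(y)$ for all $y\in Y$.
\item[(B3)] Every $K$-orbit on $\calB$ meets $\calA^+$ in exactly one point.
\item[(B4)] The map $\pi$ extends to a map $\calB\to\ago$ which is affine on apartments and satisfies $\chi(\pi(gy))=v(\chi(g))+\chi(\pi(y))$ for $\chi\in X^*(G)$.
\end{enumerate}

We abbreviate $\chi(\pi(y))$ to $\chi(y)$.

\subsection{Lattices attached to points of the building}

Let $V=\bigoplus V_\psi$ be the decomposition into weight spaces. For $x\in V(F)$, let $v(x_\psi)\in\Z\cup\{\infty\}$ be the least valuation of a coordinate of the component $x_\psi$. For $y\in\calA$ put
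\[
L_y=\bigoplus_\psi\varpi^{\ceil{\psi(y)}}V_\psi(\calO).
\]
We have $gL_y=L_{gy}$ for $g\in N(F)$. The element $\mathbf{x}_\al(a)$ maps $V_\psi(\calO)$ into $\sum_{j\geq0}a^jV_{\psi+j\al}(\calO)$, so it preserves $L_y$ when $v(a)\geq\al(y)$. By (B2), the rule $L_{gy}=gL_y$ therefore defines $L_y$ for every $y\in\calB$.

For $x\in V(F)$ set
\[
C_x=\{y\in\calB:x\in L_y\},\qquad
P(x)=C_x\cap\calA=\{y\in\calA:\psi(y)\leq v(x_\psi)\text{ for all }\psi\}.
\]

\begin{lemma}\label{lem:easy}
The set $C_x$ is convex. If $y\in C_x$ and $f\in\Z[V]_\chi$, then $v(f(x))\geq\chi(y)$.
\end{lemma}

\begin{proof}
The intersection $C_x\cap g\calA=gP(g^{-1}x)$ is a closed convex polyhedron, so the first claim follows from (B1). For the second, (B4) allows us to assume that $y\in\calA$. Every monomial of $f$ is a product of coordinates on weight spaces whose weights add up to $\chi$. Its value at $x$ has valuation at least $\chi(y)$.
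\end{proof}

\subsection{Euler integrals}

Suppose that a bounded set $X\subset\calA$ is partitioned into finitely many relatively open convex polytopes $\sigma$, and that a function $\phi$ is constant on each of them. We write
\[
\int_X\phi\deu=\sum_\sigma(-1)^{\dim\sigma}\phi(\sigma).
\]
The Euler characteristic with compact supports is additive, so this sum does not depend on the partition. It is additive in $X$ and invariant under translation.

\section{Orbits of $K$ on the building}\label{sec:orbits}

In this section we compute the contribution of one $K$-orbit. We then show that only a bounded part of the building is needed.

\subsection{The stabilizers}

\begin{lemma}\label{lem:index}
For $y\in\calA^+$, the stabilizer $K_y$ of $y$ in $K$ depends only on the integers $\ceil{\al(y)}^+$, $\al\in\Phi$. Moreover,
\[
[K:K_y]\,\vol\bigl(V(\calO)\cap L_y\bigr)=h(y)\big|_{u=q^{-1}}.
\]
\end{lemma}

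\begin{proof}
Apply (B2) to $\{0,y\}$. The group $W_y$ is generated by the reflections in the roots vanishing at $y$. Hence $K_y$ is generated by $T(\calO)$ and the groups $\mathbf{x}_\al(\varpi^{\ceil{\al(y)}^+}\calO)$.

The image of $K_y$ in $G(\FF_q)$ is the parabolic subgroup whose roots satisfy $\al(y)\leq0$. It has index $W(q)/W_y(q)$. The Iwahori factorization of $K_y$ with respect to this parabolic subgroup then gives
\[
[K:K_y]=\frac{W(q)}{W_y(q)}\prod_{\al(y)>0}q^{\ceil{\al(y)}-1}
=\frac{W(q^{-1})}{W_y(q^{-1})}\prod_{\al\in\Phi}q^{\ceil{\al(y)}^+}.
\]
Finally, the lattice $V(\calO)\cap L_y$ has volume $\prod_{\psi\in\Psi}q^{-\ceil{\psi(y)}^+}$.
\end{proof}

\subsection{The truncation}

For $b\in\ago$ and an integer $R\geq0$, put $\calB(b,R)=K\cdot\Omega(b,R)$.

\begin{lemma}\label{lem:ball}
The set $\calB(b,R)$ is convex. It is a finite polyhedral complex whose open cells are the sets $k\sigma$, where $\sigma$ is a cell of $\Omega(b,R)$ and $k\in K/K_\sigma$.
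\end{lemma}

\begin{proof}
The description of the cells follows from (B3) and Lemma \ref{lem:index}.

Let $\ggo_y$ be the lattice attached to $y$ in the adjoint representation $\ggo$. The set
\[
\{y\in\calB:\varpi^R\ggo(\calO)\subset\ggo_y\}
\]
is stable under $K$. It is convex by Lemma \ref{lem:easy}, applied to each vector of $\varpi^R\ggo(\calO)$. Its intersection with $\calA$ is given by the inequalities $\al(y)\leq R$. By (B3) and (B4), its intersection with the convex set $\pi^{-1}(b)$ is $\calB(b,R)$.
\end{proof}

\begin{lemma}\label{lem:hoffman}
There is a constant $c$, depending only on $G$ and $\Psi$, with the following property. If $x\in V(\calO)$, $b\in\pi(C_x)$ and $R\geq c\|b\|$, then $C_x$ meets $\calB(b,R)$.
\end{lemma}

\begin{proof}
By (B3), after replacing $x$ with a $K$-translate we may assume that the system
\[
\psi(y)\leq v(x_\psi)\quad(x_\psi\neq0),\qquad\pi(y)=b
\]
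has a solution $y\in\calA$. Hoffman's theorem \cite{Hoffman} bounds the distance from any point to the solution set of a solvable linear system. The bound is a constant times the largest violation of a constraint, and the constant depends only on the linear forms.

The origin satisfies all the inequalities, because $x\in V(\calO)$. It violates the equations by $O(\|b\|)$. Only finitely many sets of linear forms occur, so there is a solution with $|\al(y)|\leq c\|b\|$ for all $\al\in\Phi$. This solution lies in $W\cdot\Omega(b,R)\subset\calB(b,R)$.
\end{proof}

\section{Computation of the volumes and proof of Theorem \ref{main}}\label{sec:computation}

The computation rests on the following converse to Lemma \ref{lem:easy}. It is the only step that uses the admissibility of $p$, and we prove it in section \ref{sec:key}.

\begin{proposition}\label{prop:key}
Suppose that $p$ is admissible. For $x\in V(\calO)$ and $b\in\ago$, we have $x\in D(b)$ if and only if $b\in\pi(C_x)$.
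\end{proposition}

\subsection{The proof of Theorem \ref{volume}}

Let $c$ be as in Lemma \ref{lem:hoffman}, and let $x\in V(\calO)$. The lattice $L_y$ is constant on each cell of $\calB(b,R)$, and $C_x$ is closed in each apartment. Hence $C_x\cap\calB(b,R)$ is a subcomplex.

This subcomplex is convex by Lemmas \ref{lem:easy} and \ref{lem:ball}, so it is empty or contractible. By Proposition \ref{prop:key} and Lemma \ref{lem:hoffman}, it is nonempty exactly when $x\in D(b)$. Taking its Euler characteristic gives
\[
\mathbf{1}_{D(b)}(x)=\sum_\sigma(-1)^{\dim\sigma}\sum_{k\in K/K_\sigma}\mathbf{1}_{kL_\sigma}(x),
\]
where $\sigma$ runs over the cells of $\Omega(b,R)$. Both sums are finite, and $K$ preserves $V(\calO)$ and its measure. Integrating over $V(\calO)$, we obtain
\[
\vol D(b)=\sum_\sigma(-1)^{\dim\sigma}[K:K_\sigma]\,\vol\bigl(V(\calO)\cap L_\sigma\bigr).
\]
The theorem now follows from Lemma \ref{lem:index}. \qed

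\subsection{The rational function $\calZ$}\label{ssec:Z}

Let $\chi_1,\dots,\chi_n\in X^*(G)$ and $b_1,\dots,b_n\in\Hom(X^*(G),\Q)$ satisfy $\chi_i(b_j)=\delta_{ij}$. We write $\boldsymbol\chi=(\chi_1,\dots,\chi_n)$, $b(r)=\sum r_ib_i$ and $t^r=\prod t_i^{r_i}$. Fix an integer $c'\geq c\max_i\|b_i\|$, and consider the rational polyhedral cone
\[
\Gamma=\Bigl\{y\in\calA^+:\ \pi(y)\in\sum_i\R_{\geq0}b_i,\quad\al(y)\leq c'\sum_i\chi_i(y)\text{ for all }\al\in\Phi\Bigr\}.
\]
Each $\chi_i$ is nonnegative on $\Gamma$, and $\boldsymbol\chi$ vanishes on $\Gamma$ only at the origin. For $r\in\Z_{\geq0}^n$, the fibre of $\boldsymbol\chi|_\Gamma$ above $r$ is $\Omega(b(r),c'\sum r_i)$.

Partition $\Gamma$ into finitely many relatively open simplicial cones
\[
\tau=\R_{>0}\la_1+\dots+\R_{>0}\la_m,\qquad\la_j\in X_*(T),
\]
so that every element of $\Phi\cup\Psi$ has constant sign (positive, zero or negative) on each $\tau$. The cone $\{0\}$ is included, with $m=0$. Put $\Pi_\tau=(0,1]\la_1+\dots+(0,1]\la_m$, and define
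\begin{equation}\label{eq:M}
\calM(u,t)=\sum_\tau\ \prod_{j=1}^m\frac{1}{1-u^{e(\la_j)}t^{\boldsymbol\chi(\la_j)}}\ \sum_{r\in\Z^n}t^r\int_{\Pi_\tau\cap\boldsymbol\chi^{-1}(r)}h\deu .
\end{equation}
The inner sum is finite because $\Pi_\tau$ is bounded. For $I\subset\{1,\dots,n\}$, let $t_I$ be obtained from $t$ by setting $t_i=0$ for $i\notin I$. Define
\begin{equation}\label{eq:Z}
\calZ(u,t)=\frac{1}{t_1\cdots t_n}\sum_{I}\calM(u,t_I)\prod_{i\in I}(t_i-1).
\end{equation}
None of these data depends on $F$.

\begin{proposition}\label{prop:sum}
Suppose that $p$ is admissible. Let $\nu_1,\dots,\nu_n:V(\calO)\to\Z_{\geq0}\cup\{\infty\}$ be functions such that
\[
D(b(r))=\{x:\nu_i(x)\geq r_i\text{ for all }i\}\qquad\text{for every }r\in\Z^n_{\geq0}.
\]
Then for $|t_i|<1$ we have
\[
\int_{V(\calO)}\prod_it_i^{\nu_i(x)}\,dx=\calZ(q^{-1},t).
\]
\end{proposition}

\begin{proof}
The cone $\tau$ is the disjoint union of the translates $\Pi_\tau+\la$ with $\la\in\sum_j\Z_{\geq0}\la_j$. Let $y\in\tau$ and $\beta\in\Phi\cup\Psi$. Since $\beta$ has constant sign on $\tau$ and $\beta(\la)\in\Z$, we have
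\[
\ceil{\beta(y+\la)}^+=\ceil{\beta(y)}^++\beta(\la)^+.
\]
Consequently $e$ is additive on such $\la$, and
\begin{equation}\label{eq:shift}
h(y+\la)=h(y)\,u^{e(\la)}.
\end{equation}
Expand the geometric series in \eqref{eq:M}. By \eqref{eq:shift}, the coefficient of $t^r$ in $\calM$ is the Euler integral of $h$ over $\Gamma\cap\boldsymbol\chi^{-1}(r)$. Theorem \ref{volume} therefore gives
\[
\calM(q^{-1},t)=\sum_{r\in\Z^n_{\geq0}}\vol D(b(r))\,t^r=\int_{V(\calO)}\prod_{i=1}^n\Bigl(\sum_{0\leq j\leq\nu_i(x)}t_i^j\Bigr)dx .
\]
Now multiply together the identities
\[
t_i^{\nu_i(x)+1}=1+(t_i-1)\sum_{0\leq j\leq\nu_i(x)}t_i^j\qquad(1\leq i\leq n)
\]
and integrate over $V(\calO)$. The result is \eqref{eq:Z}.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

Extend $f_1,\dots,f_n$ to the full list $f_1,\dots,f_l$ of section \ref{ssec:inv}. The characters $\chi_i$ are linearly independent, so there are $b_1,\dots,b_n\in\Hom(X^*(G),\Q)$ with $\chi_i(b_j)=\delta_{ij}$ for all $i\leq l$ and $j\leq n$. By \eqref{eq:Dpv}, Proposition \ref{prop:sum} applies to $\nu_i(x)=v(f_i(x))$. Taking $t_i=q^{-s_i}$ proves the theorem. \qed

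\subsection{Nullcones and examples}\label{ssec:examples}

The same argument applies to the nullcone of any representation. Let $G_0$ be a split semisimple group acting on $V$. The ring $\Z[V]^{G_0}$ is finitely generated \cite{Seshadri}. Choose homogeneous generators $I_1,\dots,I_l$ of positive degree, and a common multiple $d_0$ of their degrees.

\begin{corollary}\label{cor:null}
There is a rational function $\calZ(u,t)$ such that
\[
\int_{V(\calO)}\Bigl(\max_j|I_j(x)|^{d_0/\deg I_j}\Bigr)^s\,dx=\calZ(q^{-1},q^{-s})
\]
whenever $p$ is admissible for $(G_0\times\Gm,V)$, where $\Gm$ acts by scalars.
\end{corollary}

\begin{proof}
The relative invariants of $G_0\times\Gm$ are the homogeneous invariants of $G_0$. Apply Proposition \ref{prop:sum} with $\chi_1(g,z)=z^{d_0}$ and $\nu_1(x)=\min_jd_0\,v(I_j(x))/\deg I_j$.
\end{proof}

As an example, let $\SL_2\times\Gm$ act on binary forms of degree $d\geq2$. Every $p>d$ is admissible. For $\rho\geq0$, the set $D(\rho)$ consists of the forms at which every integral homogeneous invariant $I$ has valuation at least $\rho\deg I$. In the coordinate $a=\al(y)\geq0$, the weights are $\rho+(j-d/2)a$ for $0\leq j\leq d$. Put
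\[
E(a)=\sum_{j=0}^d\ceil{\rho+(j-d/2)a}^+,\qquad
m(a)=\#\{j<d/2:\rho+(j-d/2)a\in\Z_{\geq0}\}.
\]
Pair each open interval in Theorem \ref{volume} with its right endpoint. With $u=q^{-1}$, this gives the finite sum
\[
\vol D(\rho)=u^{(d+1)\ceil{\rho}}+(1+u)\sum_{a>0}\bigl(1-u^{m(a)}\bigr)u^{E(a)-\ceil{a}}.
\]
For $d=3$, the values $\rho=1/4$ and $\rho=1/2$ give $u+u^2-u^3$ and $2u^2-u^4$. These are the classical densities of binary cubic forms whose discriminant is divisible by $\varpi$ and by $\varpi^2$.

\begin{remark}
A hypothesis on $p$ is needed. For $d=2$ and $\rho=1$ the formula gives $u^2+u^3-u^4$, which is $5/16$ at $u=1/2$. But over $\Z_2$ the discriminant of a binary quadratic form is divisible by $4$ with probability $1/2$.
\end{remark}

\begin{remark}
Reductivity is needed as well. Let $x,w$ be scalars, let $y,z$ be vectors of length $3$, and put
\[
f=x^2w+x\sum_iy_iz_i+\sum_iy_i^3 .
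\]
For all vectors $\xi$ and $\eta$, the polynomial $f$ is fixed by the linear maps
\begin{gather*}
z\mapsto z+x\eta,\qquad w\mapsto w-\textstyle\sum_iy_i\eta_i;\\
y\mapsto y+x\xi,\qquad z_i\mapsto z_i-3\xi_iy_i,\qquad w\mapsto w-\textstyle\sum_i\xi_iz_i-x\sum_i\xi_i^3 .
\end{gather*}
It is rescaled by the scalars and by $(x,y,z,w)\mapsto(x,ay,a^2z,a^3w)$. These maps generate a connected solvable group with open orbit $xf\neq0$, so $f$ is a relative invariant of a prehomogeneous vector space. The number of zeros of $f$ over $\FF_q$ is
\[
(q-1)q^6+q^4\,\#\{y\in\FF_q^3:y_1^3+y_2^3+y_3^3=0\}.
\]
The Fermat cubic is supersingular at $p\equiv2\pmod 3$ and ordinary at $p\equiv1\pmod 3$. So no single rational function of $p$ gives this number for all large primes $q=p$.
\end{remark}

\section{The invariant of degree $40$}\label{sec:quintic}

In this section $V=\Z^4\otimes\wedge^2\Z^5$, and $G$ is the quotient of $\GL_4\times\GL_5$ by the central torus $\{(z^{-2},z)\}$. This space is prehomogeneous, and it has one basic relative invariant $\Delta$, of degree $40$ \cite{SK, WY}. Here the truncation can be removed, and the cones can be taken to be faces of Weyl chambers.

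\subsection{The formula}

Write $a_1,\dots,a_4$ and $c_1,\dots,c_5$ for the coordinates on the two diagonal tori. The roots are $a_i-a_{i'}$ and $c_j-c_k$. The $40$ weights are $a_i+c_j+c_k$ with $j<k$.

The simple roots of $G$ and the lowest weight $a_4+c_4+c_5$ form a basis of $X^*(T)$. This basis is a base of a root system $\widetilde\Phi$ of type $\mathrm{E}_8$. The sets $\Phi$ and $\Psi$ consist of the elements of $\widetilde\Phi$ in which the lowest weight has coefficient $0$ and $1$, respectively. By Lemma \ref{lem:adm}, every $p\geq7$ is admissible. Since $X^*(G)$ has rank one and $\deg\Delta=\dim V$, the character of $\Delta$ is
\[
\chi=\sum_{\psi\in\Psi}\psi=10\sum_ia_i+16\sum_jc_j .
\]

Let $\tau$ be a relatively open face of a Weyl chamber of $\widetilde\Phi$. It is spanned by some of the fundamental coweights of that chamber, say $\la_1,\dots,\la_m$. As before, put $\Pi_\tau=\sum_j(0,1]\la_j$. This set is a finite union of relatively open faces of alcoves of $\widetilde\Phi$, and $h$ is constant on each face contained in $\calA^+$. For such a face $\sigma$, let $\chi_-(\sigma)$ and $\chi_+(\sigma)$ be the least and the greatest value of $\chi$ at its vertices.

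\begin{thm}\label{thm:quintic}
Suppose that $p\geq7$, and put $u=q^{-1}$ and $t=q^{-s}$. Then
\[
\int_{V(\calO)}|\Delta(x)|^s\,dx=
\sum_{\tau\subset\calA^+}\ \prod_{j=1}^m\frac{1}{1-u^{e(\la_j)}t^{\chi(\la_j)}}\
\sum_{\sigma\subset\Pi_\tau}(-1)^{\dim\sigma}h(\sigma)\Bigl(t^{\floor{\chi_-(\sigma)}}-t^{\ceil{\chi_+(\sigma)}-1}\Bigr).
\]
Here $\tau$ runs over the faces of Weyl chambers of $\widetilde\Phi$ contained in $\calA^+$, including $\{0\}$, and $\sigma$ runs over the faces of alcoves contained in $\Pi_\tau$.
\end{thm}

\subsection{Absolute convergence}

\begin{lemma}\label{lem:ineq}
For every nonzero $y\in\calA$ we have $\sum_{\psi\in\Psi}|\psi(y)|>\sum_{\al\in\Phi}|\al(y)|$.
\end{lemma}

\begin{proof}
Represent $y$ by real numbers $a_i$ and $c_j$. We may assume that $c_1\geq\dots\geq c_5$. Put $w_{jk}=c_j+c_k$ for $j<k$, and
\[
S=\sum_{i}\sum_{j<k}|a_i+w_{jk}|,\qquad A=\sum_{i<i'}|a_i-a_{i'}|,\qquad
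C=\sum_{j<k}(c_j-c_k)=4(c_1-c_5)+2(c_2-c_4).
\]
We must show that $S>2A+2C$.

For $z\in\R$, let $m$ be the number of $i$ with $-a_i\leq z$, and let $l$ be the number of pairs with $w_{jk}\leq z$. Then
\[
S-2A=\int_\R\bigl(m(10-l)+(4-m)l-2m(4-m)\bigr)\,dz .
\]
For $l=0,1,\dots,10$, the minimum of the integrand over $m\in\{0,\dots,4\}$ is
\[
0,\ 4,\ 8,\ 10,\ 12,\ 12,\ 12,\ 10,\ 8,\ 4,\ 0.
\]
This equals $2\min(l,10-l,2)+2\min(l,10-l,4)$. For $r\leq5$, the integral of $\min(l,10-l,r)$ is the sum of the $r$ largest $w_{jk}$ minus the sum of the $r$ smallest. For $r=2$ and $r=4$ it is therefore at least
\begin{align*}
(w_{12}+w_{13})-(w_{35}+w_{45})&=2(c_1-c_5)+(c_2-c_4),\\
(w_{12}+w_{13}+w_{14}+w_{23})-(w_{25}+w_{34}+w_{35}+w_{45})&=3(c_1-c_5)+(c_2-c_4),
\end{align*}
respectively. Hence $S-2A\geq2C+2(c_1-c_5)$, which suffices unless all the $c_j$ are equal.

If they are equal, put $\Sigma=\sum_i|a_i+2c_1|$. This is positive because $y\neq0$. We have $C=0$, $S=10\Sigma$ and $2A\leq6\Sigma$, so the inequality holds again.
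\end{proof}

\subsection{The proof of Theorem \ref{thm:quintic}}

For $r\in\Z$, let $M_r$ be the volume of the set of $x\in V(\calO)$ with $v(\Delta(x))\geq r$. Thus $M_r=1$ for $r\leq0$. Since $\chi=\sum\psi$, definition \eqref{eq:h} and Lemma \ref{lem:ineq} give
\begin{equation}\label{eq:decay}
e(y)-\tfrac12\chi(y)=\tfrac12\Bigl(\sum_{\psi\in\Psi}|\psi(y)|-\sum_{\al\in\Phi}|\al(y)|\Bigr)+O(1)\geq\epsilon\|y\|-O(1)
\end{equation}
for some $\epsilon>0$.

The faces of alcoves refine the cells used in Theorem \ref{volume}. The number of faces within distance $R$ of the origin grows polynomially in $R$. By \eqref{eq:decay} we may let $R\to\infty$ in that theorem, and we obtain
\[
M_r=\sum_{\sigma\subset\calA^+}h(\sigma)\int_{\sigma\cap\chi^{-1}(r)}1\deu .
\]
Take $|t|=q^{1/2}$. By \eqref{eq:decay} again, the double series for $\sum_{r\in\Z}M_rt^r$ converges absolutely. The series
\[
(1-t^{-1})\sum_{r\in\Z}M_rt^r=\sum_{r\geq0}(M_r-M_{r+1})\,t^r
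\]
is the power series of the zeta function, which thus converges on this circle.

Suppose that $\chi$ is not constant on $\sigma$. Then $\sigma\cap\chi^{-1}(r)$ is an open cell of dimension $\dim\sigma-1$ when $\chi_-(\sigma)<r<\chi_+(\sigma)$, and it is empty otherwise. If $\chi$ is constant on $\sigma$, this intersection is $\sigma$ or is empty. In both cases
\[
(1-t^{-1})\sum_{r\in\Z}t^r\int_{\sigma\cap\chi^{-1}(r)}1\deu
=(-1)^{\dim\sigma}\Bigl(t^{\floor{\chi_-(\sigma)}}-t^{\ceil{\chi_+(\sigma)}-1}\Bigr).
\]

Each face $\sigma\subset\calA^+$ lies in a unique cone $\tau$. It is uniquely the translate of a face in $\Pi_\tau$ by an element of $\sum_j\Z_{\geq0}\la_j$. Summing over these translates with \eqref{eq:shift} proves the stated identity for $|t|=q^{1/2}$. Both sides are rational in $t$, so it holds identically. \qed

\section{The proof of Proposition \ref{prop:key}}\label{sec:key}

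One implication is Lemma \ref{lem:easy}. For the other, we separate $b$ from $\pi(C_x)$ by a character of $G$. At a point where this character is maximal on $C_x$, a suitable reduction of $x$ turns out to be semistable, and this produces a relative invariant of small valuation.

\subsection{Separation by a character}

\begin{lemma}\label{lem:sep}
Let $x\in V(\calO)$ and $b\in\ago\smallsetminus\pi(C_x)$. Then there is $\chi\in X^*(G)$ which attains a maximum $\mu$ on $C_x$ and satisfies $\mu<\chi(b)$.
\end{lemma}

\begin{proof}
Consider the tuples $(n_\psi)$ of nonnegative real numbers for which $\xi=\sum n_\psi\psi$ lies in $X^*(G)\otimes\R$. They form a rational polyhedral cone. Choose finitely many integral generators of this cone for which $\xi\in X^*(G)$, and let $\Xi$ be the resulting set of characters.

Let $x'\in V(F)$. By Farkas's lemma, $\pi(P(x'))$ is defined by the inequalities $\xi\leq\sum n_\psi v(x'_\psi)$ attached to these generators, with the convention $0\cdot\infty=0$. Now $C_x$ is the union of the sets $gP(g^{-1}x)$. By (B4), the set $Q=\pi(C_x)$ is therefore a union of polyhedra, each defined by inequalities $\xi\leq j$ with $\xi\in\Xi$ and $j\in\Z$. Such polyhedra have only finitely many distinct intersections with any given bounded set, so $Q$ is closed. It is also convex, and it contains $0$.

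Let $b_0$ be the point of $Q$ nearest to $b$ for a Euclidean metric. The cone $\R_{\geq0}(Q-b_0)$ is convex and is a finite union of rational polyhedral cones. Hence it is itself a rational polyhedral cone. It does not contain $b-b_0$. So some $\chi\in X^*(G)$ is nonpositive on this cone and positive at $b-b_0$. The lemma holds with $\mu=\chi(b_0)$.
\end{proof}

\subsection{Instability over the residue field}

We quote two results. The first is the geometric reductivity of $G$ over $\Z$, due to Seshadri \cite{Seshadri}; see \cite{FK} for this formulation.

\begin{enumerate}
\item[(G1)] If $A\to B$ is an equivariant surjection of commutative rings with $G$-action, then every element of $B^G$ has a power in the image of $A^G$. In particular, over an algebraically closed field, invariants separate disjoint closed $G$-stable subsets of an affine $G$-variety.
\end{enumerate}

Fix $\chi\in X^*(G)$. Following King \cite{King}, let $G$ act on $V\times\mathbb{A}^1$ by $g(x,z)=(gx,\chi(g)^{-1}z)$. Fix also a $W$-invariant integral positive definite form on $X_*(T)$. It defines a length for all cocharacters of $G$ over $\overline\FF_q$. The second result is Kempf's theorem \cite[Theorem 3.4]{Kempf}, applied to the closed subset $V\times\{0\}$.

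\begin{enumerate}
\item[(G2)] Let $\bar x\in V(\overline\FF_q)$, and suppose that the closure of the orbit of $(\bar x,1)$ meets $V\times\{0\}$. Consider the nontrivial cocharacters $\la$ for which $\lim_{z\to0}\la(z)\bar x$ exists. On this set the function $-\langle\chi,\la\rangle/\|\la\|$ has a positive maximum. Let $\Lambda$ be the set of indivisible cocharacters attaining it. All elements of $\Lambda$ define the same parabolic subgroup $P$, and every maximal torus of $P$ contains exactly one element of $\Lambda$.
\end{enumerate}

\begin{lemma}\label{lem:kempf}
Let $\Theta\subset T_{\FF_q}$ be the image of $\mu_M$ under a cocharacter, where $p\nmid M$. Let $\bar x\in V(\FF_q)$ be fixed by $\Theta$. Suppose that $f(\bar x)=0$ for all $m\geq1$ and all $f\in\Z[V]_{m\chi}$. Then there is a cocharacter $\la$ of $G$, defined over $\FF_q$ and commuting with $\Theta$, such that $\lim_{z\to0}\la(z)\bar x$ exists and $\langle\chi,\la\rangle<0$.
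\end{lemma}

\begin{proof}
The invariants on $V\times\mathbb{A}^1$ are sums of terms $f(x)z^m$, where $f$ is a relative invariant with character $m\chi$. Over $\overline\FF_q$ they are spanned by such terms defined over $\FF_p$. By (G1), a power of each such term lifts to an invariant over $\Z$, which we may take homogeneous in $z$. So every term with $m\geq1$ vanishes at $(\bar x,1)$. Thus no invariant separates $(\bar x,1)$ from $(\bar x,0)$, and the hypothesis of (G2) holds.

By its definition, the set $\Lambda$ is stable under the Galois group and under conjugation by $\Theta(\overline\FF_q)$. Hence $P$ is defined over $\FF_q$ and is normalized by $\Theta(\overline\FF_q)$. Since $p\nmid M$, the group $\Theta$ is \'etale and is generated by a semisimple element. A parabolic subgroup is its own normalizer, so this element lies in $P$, and therefore in a maximal torus of $P$.

Choose a maximal torus $T'$, defined over $\FF_q$, of the connected centralizer of $\Theta$ in $P$. Then $T'$ is a maximal torus of $P$. The unique element of $\Lambda$ contained in $T'$ is Galois invariant and commutes with $\Theta$.
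\end{proof}

\subsection{Relative invariants at a maximum}

\begin{lemma}\label{lem:max}
Suppose that $p$ is admissible. Let $x\in V(F)$, and suppose that $\chi\in X^*(G)$ attains a maximum $\mu$ on $C_x$. Then there are $m\geq1$ and $f\in\Z[V]_{m\chi}$ such that $v(f(x))=m\mu$.
\end{lemma}

\begin{proof}
By (B4), the statement is unchanged when $x$ is replaced with a $G(F)$-translate. We may thus assume that the maximum is attained on $P(x)$.

The points of $P(x)$ where $\chi=\mu$ form a face. It contains a minimal face of $P(x)$, which is an affine subspace of the form
\[
\{y\in\calA:\psi(y)=v(x_\psi)\text{ for all }\psi\in S\},\qquad S\subset\Psi .
\]
A point of this subspace restricts to a homomorphism $\Z S\to\Z$. Let $M$ be the order of the torsion subgroup of $X^*(T)/\Z S$. Then $p\nmid M$, and this homomorphism extends to a homomorphism $X^*(T)\to\frac1M\Z$. We obtain a point $y\in P(x)$ with $\chi(y)=\mu$ and $\nu:=My\in X_*(T)$.

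Let $F'=F(\varpi^{1/M})$, with ring of integers $\calO'$ and residue field $\FF_q$. Extend $v$ to $F'$, and put $a=\nu(\varpi^{1/M})\in T(F')$. Since $y\in P(x)$, we have $a^{-1}x\in V(\calO')$. Let $\bar x\in V(\FF_q)$ be its reduction. Then
\begin{equation}\label{eq:tight}
\bar x_\psi\neq0\quad\Longleftrightarrow\quad\psi(y)=v(x_\psi).
\end{equation}
For these weights $\psi(\nu)\in M\Z$, so $\bar x$ is fixed by $\Theta=\nu(\mu_M)$.

If $f\in\Z[V]_{m\chi}$ and $f(\bar x)\neq0$, then $f(a^{-1}x)$ is a unit, and so $v(f(x))=m\,v(\chi(a))=m\mu$. Suppose, for a contradiction, that there is no such $f$ with $m\geq1$. Let $\la$ be the cocharacter provided by Lemma \ref{lem:kempf}.

We first move $\la$ into $T$. Let $H$ be the connected centralizer of $\Theta$ in $G_{\FF_q}$. It is a split reductive group with maximal torus $T$, and its roots are the $\al\in\Phi$ with $\al(y)\in\Z$. Maximal split tori of $H$ are conjugate under $H(\FF_q)$, so there is $\bar g\in H(\FF_q)$ with $\bar g\la\bar g^{-1}\in X_*(T)$.

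The group $H(\FF_q)$ is generated by the reductions of $T(\calO)$ and of the elements $\mathbf{x}_\al(z)$ with $z\in\calO$ and $\al(y)\in\Z$. For the latter,
\[
a\,\mathbf{x}_\al(z)\,a^{-1}=\mathbf{x}_\al(\varpi^{\al(y)}z)
\]
lies in $G(F)$ and fixes $y$. Hence $\bar g$ is the reduction of $a^{-1}ga$ for some $g\in G(F)$ fixing $y$. Replacing $x$ with $gx$ changes neither $y$ nor $\mu$, and it replaces $\bar x$ with $\bar g\bar x$. So we may assume that $\la\in X_*(T)$.

Since $\lim_{z\to0}\la(z)\bar x$ exists, \eqref{eq:tight} shows that $\psi(\la)\geq0$ whenever $\psi(y)=v(x_\psi)$. The other inequalities defining $P(x)$ are strict at $y$. Therefore $y-\epsilon\la\in P(x)$ for small $\epsilon>0$. But
\[
\chi(y-\epsilon\la)=\mu-\epsilon\langle\chi,\la\rangle>\mu,
\]
which contradicts the maximality of $\mu$.
\end{proof}

\subsection{End of the proof}

Let $x\in V(\calO)$, and suppose that $b\notin\pi(C_x)$. Take $\chi$ and $\mu$ from Lemma \ref{lem:sep}, and then $f\in\Z[V]_{m\chi}$ from Lemma \ref{lem:max}. We have
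\[
v(f(x))=m\mu<m\chi(b),
\]
so $x\notin D(b)$. This proves Proposition \ref{prop:key}, and with it Theorems \ref{main}, \ref{volume} and \ref{thm:quintic}. \qed

\end{document}
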